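\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\kk}{{\mathbf k}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gar}[1]{\mathbb G_{a(#1)}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\even}{{\mathrm{even}}}
\newcommand{\cEnd}{\mathop{\mathcal E\mathit{nd}}\nolimits}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
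\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Proposition]{Remark}
\newtheorem{Example}[Proposition]{Example}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Notation}[Proposition]{Notation}

\title[Quillen's theorem in a family]{Quillen's theorem for rational cohomology\\ in a family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a flat affine group scheme $G$ of finite type over a noetherian ring act on a noetherian commutative algebra $A$. We determine the positive degree part of $H^*(G,A)$ up to nilpotents and powers. At each prime it is given by the invariant functions on an explicit scheme of infinite sequences of commuting nilpotent matrices. The result extends to every noetherian algebraic stack with affine diagonal. For reductive $G$ we deduce a Hilbert--Mumford criterion for vanishing in high degrees, and for finite Grosshans filtration dimension.

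\medskip\noindent\textsc{R\'esum\'e.}
Soit $G$ un sch\'ema en groupes affine, plat et de type fini sur un anneau noeth\'erien, op\'erant sur une alg\`ebre commutative noeth\'erienne $A$. Nous d\'ecrivons $H^{>0}(G,A)$, aux nilpotents et aux puissances pr\`es, par les invariants de suites infinies de matrices nilpotentes qui commutent.
\end{abstract}

\maketitle

\section{Introduction}
Fix a commutative noetherian ring $\kk$ and a flat affine group scheme $G$ of finite type over it. Suppose $G$ acts rationally on a noetherian commutative $\kk$-algebra $A$. Our subject is the rational cohomology algebra $H^*(G,A)$ of \cite[I.4]{Jantzen}.

For reductive $G$ and finitely generated $A$ much is known about its size. It is finitely generated when $\kk$ is a field \cite{TvdK}. Over a general $\kk$, van der Kallen \cite{vdK} proves finiteness in each degree. He also shows that a good Grosshans filtration on $A$ forces every noetherian $AG$-module to have vanishing cohomology in high degrees. These theorems do not say what the algebra is. In degree zero it consists of the invariant functions on $\Spec A$. We give an answer of the same kind in higher degrees, up to nilpotents and powers.

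The model is Quillen's theorem for finite groups \cite{Quillen}; see \cite{BH}, \cite{Lau1} for nontrivial coefficients. For infinitesimal group schemes over a field, Suslin, Friedlander and Bendel \cite{SFB1}, \cite{SFB2} identify the spectrum of the cohomology with a scheme of one-parameter subgroups. For finite group schemes it is a space of equivalence classes of $\pi$-points \cite{FP07}, and for finite flat groupoids it is a Balmer spectrum \cite{Lau2}. Palmieri \cite{Palmieri} has a theorem of Quillen's type for the mod $2$ Steenrod algebra. For algebraic groups Friedlander \cite{Fr15}, \cite{Fr23} builds a support theory from the Frobenius kernels. We know of no earlier description of $H^*(G,A)$ for general $A$, even when $G$ is $\GL_N$ over a field.

To state the result, suppose for ease of description that $G$ is a closed subgroup scheme of $\GL_N$. Let $p$ be a prime. Let $C=(C_0,C_1,\dots)$ be a sequence of commuting $N\times N$ matrices in characteristic $p$, with $C_j^p=0$. Form the product
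$$g_C=\exp(tC_0)\,\exp(t^{1/p}C_1)\,\exp(t^{1/p^2}C_2)\cdots,$$
where $\exp(y)=\sum_{i<p}y^i/i!$ and where $t^\gamma=0$ for $\gamma>1$. Let $V_p$ be the reduced affine scheme
$$V_p=\{\;(x,C)\mid x\in\Spec(A/pA),\ \ g_C\text{ lies in }G\text{ and fixes }x\;\}.$$
Section \ref{exponentials} makes this precise, and defines $V_p$ without any embedding of $G$. The coordinate ring $R_p$ of $V_p$ is graded, with $A$ in degree zero and the entries of $C_j$ in degree $p^{-j}$. Let $R_p^G$ be the subring of functions that are constant on the orbits of geometric points. We will construct a ring homomorphism
$$\Phi_p:H^\even(G,A)\to R_p^G$$
which sends degree $2d$ to degree $pd$. Our main result holds for every $G$ and $A$ as in the first paragraph.

\begin{Theorem}\label{main}\
\begin{enumerate}
\item A class $z\in H^{2d}(G,A)$ with $d>0$ is nilpotent if and only if $\Phi_p(z)=0$ for all primes $p$.
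\item Let $F\in R_p^G$ be homogeneous of positive degree. Then $F^{p^n}=\Phi_p(z)$ for some $n\geq0$ and some homogeneous class $z$ that is killed by a power of $p$.
\end{enumerate}
\end{Theorem}

In part (2) one has $\Phi_\ell(z)=0$ for the primes $\ell\neq p$. If $pA=0$, both parts hold trivially in degree zero as well. Then $\Spec R_p^G\to\Spec H^\even(G,A)$ is a universal homeomorphism.

The theorem turns questions about cohomology into questions about orbits. Here is the answer to the vanishing question.

\begin{Corollary}\label{criterion}
Let $G$ be reductive over $\kk$, in the sense of SGA3, and let $A$ be finitely generated. The following are equivalent.
\begin{enumerate}
\item[(a)] $H^i(G,A)=0$ for $i\gg0$.
\item[(b)] For every noetherian $AG$-module $M$ one has $H^i(G,M)=0$ for $i\gg0$.
\item[(c)] For every $p$ and every point $(x,C)$ of $V_p$ over an algebraically closed field $K$, there is a cocharacter of $G_K$ along which $x$ has a limit and all $C_j$ tend to zero.
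\end{enumerate}
\end{Corollary}

\begin{Remark}
Infinite sequences are needed: for $G=\Z/p$ the only finite sequence in $V_p$ is zero. Note also that $G$ need not be reductive in Theorem \ref{main}, so that $H^*(G,A)$ need not be finitely generated. The proof uses neither finite generation nor the universal classes of \cite{TvdK}.
\end{Remark}

The proof leaves the affine setting several times, so we work with stacks. For a stack $\cX$ we will define $V_p(\cX)$, its graded ring of functions $R_p(\cX)$, and $\Phi_p$, in the same manner.

\begin{Theorem}\label{stacks}
Let $\cX$ be a noetherian algebraic stack with affine diagonal. Then both parts of Theorem \ref{main} hold for the maps $\Phi_p:H^\even(\cX,\cO_\cX)\to R_p(\cX)$.
\end{Theorem}

Part (1) is proved along classical lines. The difficulty in part (2) is that we must make a class out of a function. We twist a Steinberg module by a family of infinitesimal one-parameter subgroups, and so obtain a perfect complex supported on the graph of $F$. A direct image of this complex carries a self map with eigenvalue $F$. The argument by which Hopkins and Smith \cite{HS} spread $v_n$-self maps then moves a power of this self map to the structure sheaf, where it is a cohomology class. The construction requires vector bundles, which we supply by blowing up.

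Corollary \ref{criterion} is proved in section \ref{consequences}. There we also return to the Grosshans filtration and describe the Adams--Novikov $E_2$-term.

\section{Recollections and conventions}
For group schemes we follow \cite{Jantzen}. The letter $K$ denotes an algebraically closed field, which may vary. By a \emph{stack} we mean a noetherian algebraic stack with affine diagonal. A \emph{chart} is a smooth surjection from an affine scheme. We write $H^*(\cX)$ for $H^*(\cX,\cO)$, and $H^*(D)$ for $H^*(BD)$. The \v Cech complex of any affine fppf cover computes this ring, so $H^*([\Spec A/G])=H^*(G,A)$; see \cite[\S3]{Lau2}. On complexes that are uniformly bounded below, cohomology commutes with flat base change and with filtered colimits. Tensor products and inverse images of complexes are derived.

For a perfect complex $M$ put $\cEnd M=M^\vee\otimes M$. Let $\langle M\rangle$ be the thick tensor ideal of perfect complexes generated by $M$. As $M$ is a retract of $M\otimes M^\vee\otimes M$, this ideal is also generated by $M^\vee$, by $\cEnd M$, or by any $M^{\otimes n}$ with $n>0$.

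A class $f\in H^0(\cX,Q)$, with $Q$ perfect, has powers $f^n\in H^0(\cX,Q^{\otimes n})$. As $Q$ may be shifted, this covers classes of any degree. We say that $f$ is \emph{nilpotent on $M$} if $f^n\otimes\id_M=0$ for some $n$. Equivalently, the product of $f$ with $\id_M\in H^0(\cX,\cEnd M)$ is nilpotent. Such $M$ form a thick tensor ideal contained in $\langle\cone f\rangle$; see \cite[\S2]{Balmer}. We use two special cases.
\begin{itemize}
\item For $z\in H^{2d}(\cX)$ let $\Kos(z)$ be the cone of $z:\cO[-2d]\to\cO$. Then $z$ is nilpotent on $M$ if and only if $M\in\langle\Kos(z)\rangle$.
\item Let $f_M$ be the map from $\cO$ to the cone of the trace $\cEnd M\to\cO$. Then $f_M\otimes\id_M=0$. So $f_M$ is nilpotent on $L$ if and only if $L\in\langle M\rangle$.
\end{itemize}

An element is \emph{$p$-primary} if a power of $p$ kills it. The binomial theorem gives

\begin{Lemma}\label{binomial}
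If $a$, $b$ commute and $a-b$ is nilpotent and $p$-primary, then $a^{p^n}=b^{p^n}$ for $n\gg0$.\qed
\end{Lemma}

\section{Exponentials}\label{exponentials}
Fix a prime $p$. An \emph{exponent} is an element $\gamma$ of $\Z[1/p]\cap[0,1]$. It has a finite expansion $\sum_{j\geq0}\gamma_jp^{-j}$ with digits $0\leq\gamma_j<p$. For a reduced $\F_p$-algebra $R$, let $R\langle t\rangle$ be the set of formal sums $\sum a_\gamma t^\gamma$ in which the digit sums of the exponents with $a_\gamma\neq0$ are bounded.

There are only finitely many ways to write $\gamma$ as a sum of at most $b$ terms $p^{-j}$. Indeed the largest term is at least $\gamma/b$, and one uses induction on $b$. So $R\langle t\rangle$ is a ring, with $t^\gamma=0$ for $\gamma>1$. Once the bounds on digit sums are fixed, a coefficient of a product depends on a fixed finite set of coefficients of the factors.

\begin{Definition}
Let $H$ be an affine group scheme over $R$, not necessarily flat. For $g\in H(R\langle t\rangle)$ define measures $\mu_\gamma:R[H]\to R$ by $f(g)=\sum\mu_\gamma(f)t^\gamma$. Put $\theta_j=\mu_{p^{-j}}$. We call $g$ an \emph{exponential} if, in the convolution algebra, the $\theta_j$ commute and
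$$\theta_j^p=0,\qquad \mu_\gamma=\prod_j\theta_j^{\gamma_j}/\gamma_j!\,.$$
We write $\theta_g$ for $\theta_0$.
\end{Definition}

Homomorphisms send exponentials to exponentials. The exponentials of a closed subgroup $H'$ are those of $H$ that lie in $H'(R\langle t\rangle)$. Over $K$ one may rescale by $t^\gamma\mapsto\lambda^\gamma t^\gamma$ with $\lambda\in K$. This multiplies $\theta_g$ by $\lambda$.

\begin{Lemma}\label{GL}
The exponentials of $\GL_N$ are the $g_C$, where the $C_j$ commute and $C_j^p=0$. For fixed $f$ and $\gamma$, the value $\mu_\gamma(f)$ is a polynomial in the entries of finitely many $C_j$.
\end{Lemma}
\begin{proof}
Given an exponential, let $C_j$ be the action of $\theta_j$ on $R^N$. Then $g=g_C$. Conversely, let $C$ be given. As $R$ is reduced, any product of $N$ of the $C_j$ vanishes. So $g_C$ has entries in $R\langle t\rangle$ with digit sums below $N$. Its determinant is one. The last assertion follows.

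Each of the required identities between measures, when evaluated on a given $f$, thus involves finitely many $C_j$. So we may assume $C_j=0$ for $j>m$. Then $g_C=\psi(t^{p^{-m}})$ for the homomorphism
\begin{equation}\label{psi}
\psi:\Ga\to\GL_N,\qquad \psi(s)=\prod_{j\leq m}\exp(s^{p^{m-j}}C_j).
\end{equation}
Now $\mu_{np^{-m}}$ is the image of the divided power $\partial^{(n)}$, and the other $\mu_\gamma$ vanish. The identities hold in the distribution algebra of $\Ga$.
\end{proof}

For finite sequences $\theta_g$ is the operator of \cite{SFB2}. The idea of numbering the matrices so that a given module sees only finitely many of them occurs in \cite{Sobaje}, \cite{Fr15}.

\begin{Example}\label{small}
Work over $K$. By the Lemma an exponential of a product is a pair of exponentials, and $\Gm$ has only the trivial one. The exponentials of $\Ga\subset\GL_2$ are the series $\sum_jc_jt^{p^{-j}}$. With $s$ the coordinate of $\Ga$, one has $\theta_g(s^{p^j})=c_j^{p^j}$. The series lies in $\Gar r$ when $c_j=0$ for $j\geq r$. It lies in $\Z/p$ when $c_j=c_{j+1}^p$ for all $j$.
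\end{Example}

\begin{Lemma}\label{represent}
Let $H$ be an affine group scheme of finite type over a noetherian $\F_p$-algebra $S$. On reduced $S$-algebras the functor of exponentials of $H$ is represented by a reduced graded $S$-algebra. It is generated by the $\mu_\gamma(f)$, which have degree $\gamma$. A closed subgroup gives a quotient algebra.
\end{Lemma}
\begin{proof}
Choose generators $f_1,\dots,f_n$ of $S[H]$. At a generic point of $\Spec S_{\mathrm{red}}$ the group embeds in some $\GL_N$, and the embedding spreads out. By Lemma \ref{GL} and noetherian induction, one bound $b$ serves for the digit sums in all $f_i(g)$, for all exponentials over fields. Then it serves over reduced rings. Take as variables the coefficients of the $f_i(g)$ with digit sum at most $b$. The relations between the $f_i$ and the identities between the measures are homogeneous polynomial equations in these variables. Divide by the radical of the ideal they generate.
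\end{proof}

Apply this to the inertia group over a chart of the closed substack $p=0$ of $\cX$. Smooth base change preserves reducedness, so the result descends to a reduced algebraic stack $V_p(\cX)$, affine over $\cX$ and usually not noetherian. Its graded ring of functions is $R_p(\cX)$. Similarly, the ring $R_p$ of the introduction is obtained from the stabilizer group scheme over $A/pA$.

\begin{Definition}
A \emph{marked point} of $\cX$ is a pair $v=(x,g)$, with $x\in\cX(K)$ and $g$ an exponential of its stabilizer $H_x$. In characteristic zero we allow only $g=1$. So the marked points of characteristic $p$ are the geometric points of $V_p(\cX)$.
\end{Definition}

We now define $\Phi_p$. Let $x$ be an $R$-point of a chart and $g$ an exponential of $H_x$. Restriction maps the \v Cech complex of the chart to the Hochschild complex of $H_x$. As $\theta_g^p=0$ and $\theta_g(1)=0$, the substitution $u\mapsto\theta_g$ maps the latter to the cobar complex of the augmented algebra $R[u]/u^p$. Both maps are multiplicative. The even part of $\Ext^*_{R[u]/u^p}(R,R)$ is a polynomial ring $R[\zeta]$, where $\zeta$ has degree two and takes the value one on the cycle $[u^{p-1}|u]$. So $z\in H^{2d}(\cX)$ maps to $z(x,g)\zeta^d$ for some $z(x,g)\in R$.

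Explicitly, $z(x,g)$ is obtained by applying $(\theta_g^{p-1}\otimes\theta_g)^{\otimes d}$ to a cocycle. In the universal case it is a function of degree $pd$. Its value $z(v)$ at a marked point depends only on the restriction of $z$ to $BH_x$. So it descends to an element $\Phi_p(z)$ of $R_p(\cX)$. The ring homomorphism $\Phi_p$ is natural in $\cX$. In characteristic zero we let $z(v)$ be the restriction of $z$ to $\Spec K$, which vanishes if $d>0$.

\section{Vectorial groups}
Let $M$ be perfect on $\cX$ and let $v=(x,g)$ be a marked point of characteristic $p$. The fiber $M_x$ is a bounded complex of finite dimensional $H_x$-modules. Through $\theta_g$ it becomes a complex of $K[u]/u^p$-modules. Let $M_v$ be its image in the quotient of the bounded derived category of $K[u]/u^p$ by the perfect complexes. In this quotient, the stable module category, $\zeta$ identifies the double shift with the identity. Endomorphism algebras there are finite dimensional. The functor $M\mapsto M_v$ is exact.

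\begin{Definition}
The \emph{support} $\supp M$ consists of the marked points with $M_v\neq0$. In characteristic zero we ask instead that $M_x\neq0$. For $w:M\to M[2d]$ and $v$ of characteristic $p$, let $\sigma_v(w)$ be the set of \emph{eigenvalues} of $w$ at $v$. These are the $\lambda\in K$ for which $\zeta^{-d}w_v-\lambda$ is not invertible.
\end{Definition}

Both notions are compatible with inverse images and with extension of $K$.

Call a group scheme $D$ over $K$ \emph{vectorial} if $K$ has positive characteristic and $D$ embeds in some $\Ga^n$, or if $K$ has characteristic zero and $D=1$. In characteristic $p$ a vectorial group is a product of groups $\Ga$, $\Gar r$ and $\Z/p$ \cite[IV, \S3, no.~6]{DG}.

\begin{Lemma}\label{invectorial}
If $(x,g)$ is a marked point, then $g$ lies in a vectorial subgroup of $H_x$.
\end{Lemma}
\begin{proof}
We may assume the characteristic is $p$. Embed $H_x$ in $\GL_N$ and write $g=g_C$. Let $\m$ be the algebra without unit generated by the $C_j$. The group $1+\m$ is smooth, connected, commutative, unipotent and killed by $p$. So it is a power of $\Ga$ \cite[VII, Proposition 11]{SerreAG}. Intersect it with $H_x$.
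\end{proof}

\begin{Notation}
Let $W_m\subset K[s]$ be the $\Ga$-module of polynomials of degree less than $p^m$. It is the tensor product of the Frobenius twists $W_1^{(j)}$ with $j<m$. Give $s$ weight one. The weight $p$ part of $H^2(\Ga)$ is spanned by the class $\beta$ of the cocycle $(s^p+s'^p-(s+s')^p)/p$ \cite[I.4.27]{Jantzen}. For $a\in H^1(H)=\Hom(H,\Ga)$ put $\beta(a)=a^*\beta$. Applying $\theta_g^{p-1}\otimes\theta_g$ to the cocycle gives
\begin{equation}\label{beta}
\beta(a)(g)=\theta_g(a)^p.
\end{equation}
Let $\eta$ be a generator of $H^2(\Z/p,\Z)$. By Example \ref{small} and \eqref{beta}, the map $e\mapsto\eta(e)$ is a bijection from the exponentials of $\Z/p$ over $K$ onto $K$.
\end{Notation}

We need two facts about $\Lambda=K[u_1,\dots,u_n]/(u_1^p,\dots,u_n^p)$, the group algebra of $(\Z/p)^n$. Let $M$ be a bounded complex of finite $\Lambda$-modules. Its \emph{rank variety} is the closed cone of those $a\in K^n$ for which $M$ is not perfect over $K[u]/u^p$, with $u$ acting as $\sum a_iu_i$. First, if $a\neq0$, this condition is unchanged when terms of order at least two are added to $\sum a_iu_i$ \cite{Carlson}, \cite[Proposition 2.2]{FP05}. Second, if the rank variety of $L$ lies in that of $M$, then $L$ is in the thick subcategory generated by $M$ \cite{AS}, \cite{BCR}, \cite{CI}.

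\begin{Lemma}\label{vectorial}
Let $D$ be vectorial in characteristic $p$ and let $L$, $M$ be perfect on $BD$.
\begin{enumerate}
\item Every homogeneous function on the scheme of exponentials of $D$ has a $p^n$-th power of the form $\Phi_p(z)$.
\item $\supp M$ is the common zero set of finitely many homogeneous even classes.
\item If $\supp L\subset\supp M$, then $L\in\langle M\rangle$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Write $D$ as a product, with coordinates $s_i$. The functions in (1) are polynomials in the coefficients $c_{ij}$ of Example \ref{small}. As $c_{ij}^{p^{j+1}}=\Phi_p(\beta(s_i^{p^j}))$, we get (1).

The coalgebra $K[D]$ is a directed union of subcoalgebras $\bigotimes_iW_{m_i}$. The dual of such a subcoalgebra is an algebra $\Lambda$ as above, with generators dual to the $s_i^{p^j}$, $j<m_i$. Choose it so that $L$ and $M$ are complexes of $\Lambda$-modules. The linear part of $\theta_g$ in $\Lambda$ is the vector $(c_{ij}^{p^j})_{j<m_i}$, and every vector occurs.

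We claim that $g\in\supp M$ if and only if this vector is in the rank variety. This is clear for $g=1$. Otherwise we enlarge the $m_i$ until the vector is nonzero. This replaces the rank variety with its inverse image under a projection, and now the first fact applies. The claim and (1) give (2). The claim and the second fact give (3).
\end{proof}

\begin{Lemma}\label{tensor}
Let $L$, $M$ be perfect on a stack $\cX$ and let $z\in H^{2d}(\cX)$.
\begin{enumerate}
\item $\sigma_v(z\otimes\id_M)\subset\{z(v)\}$ for $v$ of positive characteristic.
\item $\supp(L\otimes M)=\supp L\cap\supp M$, and $\supp\Kos(z)$ is the zero set of $z$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Characteristic zero is trivial. So by Lemma \ref{invectorial} we may take $\cX=BD$, with $D$ vectorial in characteristic $p$. The endomorphism $\zeta^{-d}(z\otimes\id_M)_v-z(v)$ is natural in $M$, is compatible with shifts, and vanishes for $M=K$. As $D$ is unipotent, every $M$ is built from shifts of $K$ by finitely many cones. So the endomorphism is nilpotent. This proves (1).

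It follows that $\supp(L\otimes\Kos(z))$ is the zero set of $z$ in $\supp L$. By Lemma \ref{vectorial} any $M$ generates the same ideal as a finite tensor product of objects $\Kos(z_i)$. Replacing $M$ with this product changes neither $\supp M$ nor $\supp(L\otimes M)$, since on $BD$ every thick subcategory is an ideal. This proves (2).
\end{proof}

\section{Nilpotence}
We wish to prove

\begin{Proposition}\label{nilpotence}
Let $Q$ be perfect on a stack $\cX$. A class $f\in H^0(\cX,Q)$ is nilpotent if its restriction to $BD$ is nilpotent for every vectorial subgroup $D$ of the stabilizer of every geometric point.
\end{Proposition}

The reduction to stabilizers is modeled on \cite{Thomason}, \cite{Lau1}. The flag variety is used as in \cite{Quillen}, \cite{SFB2}, \cite{Suslin}. Unipotent groups are treated by Serre's method \cite{Serre65}, which was adapted to finite group schemes in \cite{Wilkerson}, \cite{SFB2}, \cite{Bendel}.

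\begin{Lemma}\label{openclosed}
If $f$ is nilpotent after restriction to a closed substack $\cZ$ and after restriction to its complement $\cU$, then $f$ is nilpotent.
\end{Lemma}
\begin{proof}
Replace $f$ with a power that vanishes on both. Let $I$ be the ideal of $\cZ$. Then $f$ comes from $H^0(I\otimes Q)$, so $f^m$ comes from $H^0(I^m\otimes Q^{\otimes m})$. The colimit of the $R\mathcal Hom(I^m,Q)$ is the derived direct image of $Q|_\cU$, as one checks on a chart. Hence $\varinjlim\Hom(I^m,Q)=H^0(\cU,Q)$. So the composite of $I^m\to\cO$ with $f$ vanishes for large $m$. Then $f^{m+1}=0$.
\end{proof}

\begin{Lemma}\label{tounipotent}
It suffices to prove the Proposition for $\cX=BU$, with $U$ a unipotent group scheme over an algebraically closed field.
\end{Lemma}
\begin{proof}
We first show that $f$ is nilpotent if it is so on every $BH_x$. By Lemma \ref{openclosed} and noetherian induction we may assume $\cX$ reduced, and we need only find a nonempty open substack on which $f$ is nilpotent. By \cite[Tag 06RC]{Stacks} we may shrink $\cX$ to a gerbe over the spectrum of a domain $R$. Let $K$ be an algebraic closure of its fraction field. Then $\cX_K=BH_x$, and $H^0(\cX_K,Q^{\otimes n})=H^0(\cX,Q^{\otimes n})\otimes_RK$. So a nonzero element of $R$ kills a power of $f$, as required.

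Next let $\cX=BH$ with $H\subset\GL_N$ over $K$. Let $Y$ be the flag variety of $\GL_N$. As $R\Gamma(Y,\cO)=K$, we may replace $BH$ with $[Y/H]$. By the first step we are reduced to a group $H$ of upper triangular matrices. It has a normal unipotent subgroup $U$ with diagonalizable quotient, so restriction to $U$ is injective on cohomology.
\end{proof}

Now let $U$ be unipotent over $K$ and let $f\in H^0(U,Q)$. In characteristic $p$ we write $\Fr a$ for the $p$-th power of an additive function $a$.

\begin{Lemma}\label{kernel}
Let $\varphi:U\to\Ga$ be a homomorphism and let the restriction of $f$ to $\ker\varphi$ be nilpotent. In characteristic zero $f$ is nilpotent. In characteristic $p$ it is nilpotent on $\bigotimes_{j<m}\Kos(\beta(\Fr^j\varphi))$ for some $m$.
\end{Lemma}
\begin{proof}
We may assume the restriction is zero. Let $\bar U$ be the image of $\varphi$. By Shapiro's lemma $f$ dies in $H^0(U,Q\otimes K[\bar U])$. As $K[s]$ is an injective $\bar U$-module, the inclusion $K\to K[s]$ factors through $K[\bar U]$. So $f$ dies in $H^0(U,Q\otimes W)$ for a finite dimensional submodule $W\supset K$ of $K[s]$. Therefore $f$ factors through $\id_Q\otimes\varphi^*h$, where $h:(W/K)[-1]\to K$ is the connecting map. In characteristic zero $h^{\otimes2}=0$, because $\Ga$ has cohomological dimension one.

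In characteristic $p$ we may take $W=W_m$. Then $h^{\otimes n}\otimes\id_W$ is a class of weight zero in
$$H^n\big(\Ga,((W/K)^\vee)^{\otimes n}\otimes\cEnd W\big).$$
The coefficient module is injective over $\Gar m$, because $W$ is. So this group is the $n$-th cohomology of $\Ga/\Gar m$ with values in the $\Gar m$-invariants. The weights of the coefficient module are at least $-(n+1)(p^m-1)$. So the weights of normalized $n$-cochains of $\Ga/\Gar m$ are at least $np^m-(n+1)(p^m-1)$. This is positive for $n\geq p^m$. Thus $f$ is nilpotent on $\varphi^*W_m$.

Differentiation gives an exact sequence $0\to K\to W_1\to W_1\to K\to0$. Its class has weight $p$ and is nonzero on $\Gar1$, so it is a nonzero multiple of $\beta$. Hence $\Kos(\beta)\in\langle W_1\rangle$. Twist by Frobenius and take tensor products.
\end{proof}

\begin{Lemma}\label{Serre}
Suppose the characteristic is $p$ and $U$ is not vectorial. For every $K$-algebra homomorphism $\xi:H^\even(U)\to K$ there is a nonzero $\varphi\in H^1(U)$ with $\xi(\beta(\Fr^j\varphi))=0$ for all $j\geq0$.
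\end{Lemma}
\begin{proof}
Let $U'$ be the intersection of the kernels of all additive functions. Then $U/U'$ is vectorial, so $U'\neq1$. By unipotence $H^1(U')^{U/U'}\neq0$. As $H^1(U/U')\to H^1(U)$ is bijective, the five term exact sequence provides a nonzero class in $H^2(U/U')$ that dies in $H^2(U)$. By the K\"unneth formula and \cite[I.4.27]{Jantzen}, the group $H^2(U/U')$ modulo $\beta(H^1)$ is a quotient of $\bigwedge^2H^1$. So in $H^2(U)$ there is a relation
\begin{equation}\label{relation}
\sum_{i=1}^na_ib_i+\beta(c)=0,
\end{equation}
where the $a_i$, $b_i$ are linearly independent in $H^1(U)$, and $n>0$ or $c\neq0$.

The Hochschild complex is a cosimplicial commutative algebra. So its cohomology has natural additive Steenrod operations $P^i$ and $\tilde P^i$, the latter usually written $\beta P^i$ \cite{Epstein}, \cite{May}, \cite[\S1]{SFB2}. For $p=2$ read $Sq^{2i}$ and $Sq^{2i+1}$. They satisfy the Cartan formula. The operation $P^i$ is the $p$-th power in degree $2i$ and vanishes in lower degrees, and $\tilde P^i$ vanishes in degrees up to $2i$. For $a\in H^1$ one has
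$$P^0a=\Fr a,\qquad\tilde P^0a=\beta(a),\qquad P^0\beta(a)=\beta(\Fr a),\qquad\tilde P^0\beta(a)=0.$$
The second formula holds up to a fixed unit of $\F_p$, which will not matter.

Define a linear form $\chi$ on $H^1(U)$ by $\chi(a)^p=\xi(\beta(a))$. Call $\varphi$ \emph{null} if $\chi(\Fr^j\varphi)=0$ for all $j\geq0$. Suppose that only zero is null. If $n=0$, then applying $P^0$ repeatedly to \eqref{relation} shows that $c$ is null. So $n>0$.

For $j\geq1$ apply $\tilde P^{p^{j-1}}P^{p^{j-2}}\cdots P^pP^1\tilde P^0$ to \eqref{relation}. (For $j=1$ this means $\tilde P^1\tilde P^0$.) The result is
$$\sum_i\Big(\beta(a_i)^{p^j}\beta(\Fr^jb_i)-\beta(b_i)^{p^j}\beta(\Fr^ja_i)\Big)=0,$$
which also holds for $j=0$. Applying $\xi$ we find that $\sum_i(\chi(a_i)b_i-\chi(b_i)a_i)$ is null, hence zero. So $\chi$ vanishes on the span $T$ of the $a_i$, $b_i$. Then $\Fr$ is injective on $T$, as an element of its kernel would be null. So $P^0$ turns \eqref{relation} into a relation of the same form, with $T$ replaced by $\Fr T$. By induction $\chi$ vanishes on every $\Fr^jT$. Then $a_1$ is null, a contradiction.
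\end{proof}

The next lemma produces a suitable $\xi$. It plays the role of the generic points of \cite{BIKP}.

\begin{Lemma}\label{point}
Suppose the characteristic is $p$ and $f$ is not nilpotent. After enlarging $K$, there is a $K$-algebra homomorphism $\xi:H^\even(U)\to K$ such that $f$ is not nilpotent on any finite product $\bigotimes_j\Kos(y_j)$ with the $y_j$ homogeneous in $\ker\xi$.
\end{Lemma}
\begin{proof}
Work on $U\times\Z/p$. By the K\"unneth formula $\eta f$ is not nilpotent. Let $e$ be any non-nilpotent class, with perfect coefficients, that is divisible by $\eta$. Let $z\in H^{2d}(U)$. We claim that, after enlarging $K$, there is $a\in K$ such that $e$ is not nilpotent on $\Kos(z-a\eta^d)$.

If a class $e'$ is nilpotent on $\Kos(y)$, then a power of $e'$ is divisible by $y$. So if $e'y$ is also nilpotent, then $e'$ is nilpotent. Now suppose the claim fails, and first take $a$ transcendental over $K$. Clearing denominators we get
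$$q(a)\,e^m=(z-a\eta^d)\,h(a),$$
with $0\neq q\in K[a]$ and with $h$ a polynomial whose coefficients are classes over $K$. Invert $\eta$ and substitute $a=z/\eta^d$. As $\eta$ divides $e$, we find that $e\prod_j(z-\alpha_j\eta^d)$ is nilpotent, where the $\alpha_j\in K$ are the roots of $q$. By assumption $e$ is nilpotent on each $\Kos(z-\alpha_j\eta^d)$. So we may remove the factors one at a time. Then $e$ is nilpotent. This contradiction proves the claim.

Choose a countable basis $z_1,z_2,\dots$ of the positive degree part of $H^\even(U)$, with $z_i$ of degree $2d_i$. Apply the claim repeatedly, each time multiplying $e$ by the identity class of the new Koszul object. Over the union of the fields we obtain scalars $a_i$ such that $\eta f$ is nilpotent on none of the
$$L_n=\bigotimes_{i\leq n}\Kos(z_i-a_i\eta^{d_i}).$$
Let $\mathfrak a\subset H^\even(U)[\eta]$ be the ideal generated by the $z_i-a_i\eta^{d_i}$. Each homogeneous element of $\mathfrak a$ is nilpotent on $L_n$ for large $n$. So $\mathfrak a$ contains no power of $\eta$, and the quotient ring is $K[\eta]$. Put $\eta=1$ to obtain $\xi$. If the $y_j$ are as in the Lemma, they lie in $\mathfrak a$. So $L_n\in\langle\bigotimes_j\Kos(y_j)\rangle$ for large $n$, and the Lemma follows.
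\end{proof}

\subsection*{End of proof of Proposition \ref{nilpotence}}
Let $f$ be non-nilpotent on a unipotent group $U$ that is not vectorial. After enlarging $K$, there is a nonzero $\varphi:U\to\Ga$ such that $f$ is non-nilpotent on $\ker\varphi$. In characteristic zero any nonzero $\varphi$ will do, by Lemma \ref{kernel}. In characteristic $p$ combine Lemmas \ref{point}, \ref{Serre} and \ref{kernel}. Repeat with $\ker\varphi$. The process stops, as otherwise we get an infinite descending chain of closed subgroup schemes over the union of the fields. It stops at a vectorial group.\qed

\begin{Corollary}\label{detect}
Let $L$, $M$ be perfect on a stack $\cX$.
\begin{enumerate}
\item $L\in\langle M\rangle$ if and only if $\supp L\subset\supp M$.
\item A class $z\in H^{2d}(\cX)$ is nilpotent on $L$ if and only if it vanishes on $\supp L$.
\end{enumerate}
\end{Corollary}
\begin{proof}
In (1) necessity follows from Lemma \ref{tensor}. For sufficiency apply the Proposition to the product of $f_M$ and $\id_L$, using Lemma \ref{vectorial}(3). For (2) take $M=\Kos(z)$.
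\end{proof}

\section{The Steinberg module}
For $\GL_N$ put $\rho=(N-1,\dots,1,0)$, and let $S_r$ be the costandard module $\nabla((p^r-1)\rho)$ over $\Z$. Its rank is a power of $p$. In characteristic $p$ we write $\St(V)$ for the module $S_1$ of $\GL(V)$. It is simple and projective over the first Frobenius kernel, and $S_r$ is the tensor product of the twists $\St(V)^{(j)}$ with $j<r$ \cite[II.3.18, II.3.19, II.10.2]{Jantzen}.

\begin{Lemma}\label{Steinberg}
In characteristic $p$, the exponential $g_C$ is in the support of $S_r$ if and only if $C_0=\dots=C_{r-1}=0$.
\end{Lemma}
\begin{proof}
The Frobenius map sends $g_C$ to $g_{C'}$, where $C'_j$ is the Frobenius twist of $C_{j+1}$. So by Lemma \ref{tensor} we may take $r=1$. By Lemma \ref{GL} we may assume $C_j=0$ for $j>m$. Put $V=K^N$.

Suppose $C_0\neq0$. Among the sequences $(C_0,\dots,C_m)$ the support is closed, by a rank condition on $\theta_g$. It is stable under conjugation and rescaling. We will degenerate $C$. Put $d_j=(m+1)p^{m+1-j}$. Give $C_0$ weight $d_0$, and give $C_j$ weight $d_j+1$ for $j\geq1$. Let $V_{\geq n}$ be the sum of the images of the monomials in the $C_j$ of weight at least $n$. One has $(p-1)\sum_{j=1}^m(d_j+1)\leq d_0$. So a nonzero monomial of weight more than $d_0$ is a proper multiple of $C_0$. By Nakayama's lemma $V_{\geq d_0+1}$ is strictly contained in $C_0V$. Thus $C_0$ induces a nonzero map $C_0'$ of degree $d_0$ on the associated graded.

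Split the filtration and conjugate by the cocharacter that acts as $\lambda^n$ in degree $n$. Also rescale, multiplying $C_j$ by $\lambda^{-d_j}$. The limit for $\lambda\to0$ is $(C_0',0,\dots,0)$. This exponential lies in a subgroup $\Gar1$ of the Frobenius kernel, and its $\theta$ generates the group algebra of that subgroup. So it acts freely on $\St(V)$. The limit is not in the support, hence neither is $C$.

Now suppose $C_0=0$. The homomorphism $\psi$ of \eqref{psi} then has degree less than $p^m$ in $s$, and $\theta_g$ is the image of $\partial^{(p^m)}$. So the coaction embeds the $\Ga$-module $V$ in $V'=W_m^{\oplus N}$. Grade $V'$ by the degree in $s$, with weights $0\leq a_i<p^m$. This grades $\St(V')$, and $\partial^{(p^m)}$ acts on it with degree $-p^m$. Up to a monomial the Poincar\'e polynomial of $\St(V')$ is
$$\prod_{i<j}\big(1+q^{a_i-a_j}+\dots+q^{(p-1)(a_i-a_j)}\big).$$
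As $|a_i-a_j|<p^m$, no factor vanishes at a primitive complex $p^{m+1}$-th root of unity. So this polynomial is not divisible by $1+q^{p^m}+\dots+q^{(p-1)p^m}$. Hence $\partial^{(p^m)}$ does not act freely on $\St(V')$.

It remains to pass from $V'$ to $V$. Let $P\subset\GL(V')$ be the stabilizer of $V$. It contains the image of $\Ga$. The module $\St(V')$ is induced from a $P$-module $T$, the tensor product of $\St(V)$, $\St(V'/V)$ and a character. Restrict sections of the associated bundle on $\GL(V')/P$ to the Frobenius neighborhood of the base point. This map is injective, since $\St(V')$ is simple over the Frobenius kernel. It is bijective by a count of dimensions. Filtering by powers of the maximal ideal $\m$ of the neighborhood, we get a $P$-filtration of $\St(V')$ with layers $\m^i/\m^{i+1}\otimes T$. So $\St(V')\in\langle\St(V)\rangle$ over $\Ga$. Therefore $g_C\in\supp\St(V)$.
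\end{proof}

\section{Prescribing the support}
Let $\cE$ be a vector bundle of rank $N$ on $\cX$. At a marked point $v=(x,g)$ of characteristic $p$, the action of $g$ on $\cE_x$ is given by a sequence $C_j(v)$ of endomorphisms. Write $C_{<r}(v)$ for its first $r$ terms.

Fix $r\geq1$ and $\delta>0$. Let $\Pi$ be the $\GL_N$-module of integral polynomials on $\gl_N^r$ that are homogeneous of degree $\delta$, where the entries of the matrix with index $j$ have degree $p^{-j}$. Let $\cP$ be the vector bundle associated with $\cE$ and $\Pi$.

\begin{Proposition}\label{realize}
Let $\cJ\to\cP$ be a map of vector bundles, with $\cJ$ of rank $m$. Let $Z$ be the set of marked points $v=(x,g)$ of characteristic $p$ such that the image of $\cJ_x$ vanishes at $C_{<r}(v)$. Then $Z$ is the support of a perfect complex.
\end{Proposition}

We need two lemmas on direct images. A subscript $D$ denotes base change to $BD$, where $D$ is a vectorial subgroup of a stabilizer.

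\begin{Lemma}\label{image}
Let $q:\cY\to\cX$ be a morphism of finite type between stacks. Let $L$ be perfect on $\cY$ and suppose $M=Rq_*\cEnd L$ is perfect.
\begin{enumerate}
\item $q(\supp L)\subset\supp M$.
\item Suppose the formation of $M$ commutes with base change to $BD$. If $z\in H^{2d}(D)$ vanishes on the image of $\supp L_D$, then it vanishes on $\supp M_D$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The unit $\cO\to\cEnd L$ factors through $q^*M$. So $L$ is a retract of $q^*M\otimes L$, which gives (1). In (2) the class $z$ is nilpotent on $L_D$ by Corollary \ref{detect}. Then it is nilpotent on $\cEnd L_D$, and on its direct image $M_D$.
\end{proof}

\begin{Lemma}\label{finite}
Let $S$ be a noetherian ring and let $E$ be $\Z/p$ or, if $pS=0$, the group $\Gar r$. Let $L$ be perfect on $BE_S$. Suppose its geometric fibers are perfect over the group algebra of $E$. Then $R\Gamma(E,L)$ is perfect over $S$, and its formation commutes with base change.
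\end{Lemma}
\begin{proof}
The group algebra $\Lambda$ of $E$ is commutative and finite free over $S$. By hypothesis the derived tensor product of $L$ with any residue field of $\Lambda$ is bounded. So $L$ is perfect over $\Lambda$. It therefore suffices to treat $L=\Lambda$. This module is isomorphic to $S[E]$, whose cohomology is $S$ in degree zero.
\end{proof}

By Lemma \ref{vectorial}(3) the hypothesis holds when, on each fiber, only the trivial exponential of $E$ can lie in the support.

\subsection*{Plan}
The Steinberg module cuts out the condition $C_{<r}=0$. We twist it by the inverse of a one-parameter subgroup with parameter $y$. It then cuts out the condition that $C_{<r}$ is a rescaling of $y$. On $y$ we can impose equations with an ordinary Koszul complex. Finally we eliminate $y$ by a proper direct image. The universal one-parameter subgroup was used to construct bundles in \cite{FP11}.

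\subsection*{Proof of Proposition \ref{realize}}
Supports commute with inverse images, so it suffices to treat the universal case. There $\cX=[X/\Gamma]$, where $\Gamma=\GL_N\times\GL_m$ and $X$ is the affine space $\Hom(\Z^m,\Pi)$. We first work over $\F_p$.

Let $Y$ be the scheme of commuting tuples $y=(y_0,\dots,y_{r-1})$ of matrices with $y_j^p=0$, with the origin removed. Put $E=\Gar r$ and
$$\psi_y:E\to\GL_N,\qquad\psi_y(s)=\prod_{j<r}\exp(s^{p^{r-1-j}}y_j).$$
For a scalar $c$ put $c\cdot y=(c^{p^{r-1-j}}y_j)_j$, so that $\psi_{c\cdot y}(s)=\psi_y(cs)$. Let $\lambda\in\Gm$ act on $Y$ in this way, and on $E$ by $s\mapsto\lambda^{-1}s$. Let $\Gamma$ act on $Y$ by conjugation through $\GL_N$, and let $E$ act trivially. Put
$$q:\cY=\big[X\times Y\,/\,\Gamma\times(E\rtimes\Gm)\big]\to\cX.$$
To a group element $h\,s\,\lambda$ that moves $y$ to $y'$ assign $\psi_{y'}(s)^{-1}\bar h$, where $\bar h$ is the image of $h\in\Gamma$ in $\GL_N$. This is a cocycle, because $\psi_{h(\lambda\cdot y)}(\lambda^{-1}s)=\bar h\psi_y(s)\bar h^{-1}$. So it defines a morphism $\kappa:\cY\to B\GL_N$.

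Let $L'$ be the equivariant Koszul complex of the $m$ equations $x(y)=0$. Its support consists of all marked points over their zero locus, as there it has a trivial summand. View $W_{r-1}$ as a module for $E\rtimes\Gm$, and put
$$L=\kappa^*S_r\otimes W_{r-1}\otimes L'.$$

We compute $\supp L$. As $\Gm$ has no nontrivial exponentials, a marked point of $\cY$ is a tuple $(x,y,g,e)$. Here $g$ is an exponential of $\Gamma$ that fixes $x$ and $y$, and $e=\sum_{j<r}c_jt^{p^{-j}}$ is one of $E$. Write $\bar g=g_C$. The $C_i$ commute with the $y_j$. The module $W_1^{(j)}$ is free over $\theta_e$ exactly when $c_j\neq0$. So the factor $W_{r-1}$ imposes that $e=ct^{p^{1-r}}$ for some $c\in K$. For such $e$ the image of the marked point under $\kappa$ is $g_C\,g_{c\cdot y}^{-1}$. This is an exponential, say $g_{C'}$, and the $C'_i$ commute with the $y_j$. From $g_C=g_{c\cdot y}\,g_{C'}$ one sees that $C'_{<r}=0$ if and only if $C_{<r}=c\cdot y$. So by Lemmas \ref{tensor} and \ref{Steinberg} the support of $L$ is given by
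\begin{equation}\label{support}
x(y)=0,\qquad e=ct^{p^{1-r}},\qquad C_{<r}=c\cdot y\qquad\text{for some }c\in K.
\end{equation}

If $g=1$ then \eqref{support} forces $e=1$, because $y\neq0$. So Lemma \ref{finite} applies, and the direct image of $\cEnd L$ on $[X\times Y/\Gamma\times\Gm]$ is perfect and commutes with base change. Next, $[Y/\Gm]$ is a closed substack of a weighted projective stack over $\F_p$. The direct image along it is the degree zero part of a finite \v Cech complex. It preserves bounded coherent complexes and commutes with base change. As $X$ is regular, $M=Rq_*\cEnd L$ is perfect, and Lemma \ref{image} applies in full.

By \eqref{support} we have $q(\supp L)\subset Z$. Conversely, if $v\in Z$ and $C_{<r}(v)\neq0$, take $y=C_{<r}(v)$ and $c=1$. Then Lemma \ref{image}(1) shows $v\in\supp M$. Now let $v=(x,g)\notin Z$, and choose a vectorial $D\subset H_x$ that contains $g$. One of the equations of $Z$ gives a homogeneous function on the exponentials of $D$ that is nonzero at $g$. By Lemma \ref{vectorial}(1) a power of it comes from a class $z$. Lemma \ref{image}(2) then shows $v\notin\supp M$. As $\delta>0$, the set $Z$ contains all $v$ with $C_{<r}(v)=0$. Thus $M'=M\oplus S_r$ has support $Z$.

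Finally return to $\Z$, and let $i$ be the inclusion of the divisor $p=0$ in $[X/\Gamma]$. The complex $i_*\cEnd M'$ is perfect and vanishes off the divisor. Its restriction to the divisor is an extension of $\cEnd M'$ by a shift of it. So its support lies in $Z$. It contains $Z$ by Lemma \ref{image}(1).\qed

\section{Self maps}
In this section $p$ is fixed, and eigenvalues are taken at marked points of characteristic $p$. Put $\tilde\cX=\cX\times B(\Z/p)$. Its marked points are pairs $(v,e)$. The extra factor lets us express eigenvalues by supports.

\begin{Lemma}\label{eigen}
Let $M$ be perfect on $\cX$ and let $w:M\to M[2d]$, with $d>0$.
\begin{enumerate}
\item On $\tilde\cX$ one has $(v,e)\in\supp\cone(w-\eta^d)$ if and only if $\eta(e)^d\in\sigma_v(w)$.
\item $\sigma_v(w^\vee)=\sigma_v(w)$, and $\sigma_v(w\otimes\id_L)\subset\sigma_v(w)$ for $L$ perfect.
\item If $w$ is $p$-primary and $\sigma_v(w)\subset\{0\}$ for all $v$, then $w$ is nilpotent under composition.
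\end{enumerate}
\end{Lemma}
\begin{proof}
The map $\eta^d\otimes\id_M$ commutes with $w$. By Lemma \ref{tensor} its only possible eigenvalue at $(v,e)$ is $\eta(e)^d$. This gives (1). As $\eta(e)^d$ takes all values, (2) follows by dualizing the cone or tensoring it with $L$.

For (3) first assume $p=0$ on $\cX$. By (1) and Corollary \ref{detect}, $\eta$ is nilpotent on $\cone(w-\eta^d)$. Put $T=H^*(\cX,\cEnd M)$. Then multiplication by $w-\eta^d$ is bijective on $T\otimes H^*(\Z/p,\F_p)[\eta^{-1}]$, hence on its summand $T[\eta^{\pm1}]$. So the inverse $-\sum_{i\geq0}w^i\eta^{-d(i+1)}$ of $w-\eta^d$ in $T((\eta^{-1}))$ is a finite sum. Thus $w$ is nilpotent.

In general this shows that a power of $w$ comes from $H^*(\cX,I\otimes\cEnd M)$, with $I=p\cO$. Higher powers come from $H^*(\cX,I^n\otimes\cEnd M)$ with $n$ as large as we like. Say $p^aw=0$. As $\cX$ is noetherian, some $I^c$ has no $p$-torsion. Then $p^a:I^c\to I^{c+a}$ is an isomorphism, so the inclusion $I^{c+a}\to\cO$ is divisible by $p^a$. Hence a power of $w$ is divisible by $p^a$, and the next power is zero.
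\end{proof}

Now fix $F\in R_p(\cX)$, homogeneous of degree $pd$ with $d$ a positive integer.

\begin{Definition}
An \emph{$F$-map} on a perfect complex $M$ is a $p$-primary map $w:M\to M[2dp^n]$, for some $n\geq0$, with $\sigma_v(w)\subset\{F(v)^{p^n}\}$ for all $v$.
\end{Definition}

The $p$-th power of an $F$-map is an $F$-map. Our goal is an $F$-map on $\cO$. The proof of the next lemma is that of \cite[\S3]{HS}, transported to our setting.

\begin{Lemma}\label{thick}
The perfect complexes that admit an $F$-map form a thick tensor ideal.
\end{Lemma}
\begin{proof}
Shifts are clear and Lemma \ref{eigen}(2) takes care of tensor products. Let $w$, $w'$ be $F$-maps on $M$, $M'$, which we may take of the same degree. Then $w^\vee\otimes\id$ and $\id\otimes w'$ are commuting $F$-maps on $M^\vee\otimes M'$. Their difference is nilpotent by Lemma \ref{eigen}(3). By Lemma \ref{binomial} they become equal when we replace $w$, $w'$ with their $p^n$-th powers, for $n$ large. Then $w'a=aw$ for every $a:M\to M'$.

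Taking for $a$ an idempotent of $M$, we see that retracts inherit $F$-maps. For general $a$, complete $(w,w')$ to a map of triangles by a self map $w''$ of $\cone(a)$. By the five lemma $\sigma_v(w'')\subset\sigma_v(w)\cup\sigma_v(w')$. If $p^c$ kills $w$ and $w'$, then $(p^cw'')^2=0$. So the $p$-th power of $w''$ is an $F$-map.
\end{proof}

Call a vector bundle $\cE$ of positive rank \emph{faithful} if the map from the inertia group to $\GL(\cE)$ is a closed immersion. Then, by Lemmas \ref{GL} and \ref{represent}, a homogeneous function on $V_p(\cX)$ is given on a chart by a homogeneous polynomial in $C_{<r}$, for $r$ large. The \emph{graph} of $F$ is the set of marked points $(v,e)$ of $\tilde\cX$, of characteristic $p$, with $F(v)=\eta(e)^d$.

\begin{Proposition}\label{graph}
Suppose that $\cX$ has a faithful vector bundle, and that the graph of $F$ is the support of a perfect complex $L$. Then $\cO$ admits an $F$-map.
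\end{Proposition}
\begin{proof}
Let $q:\tilde\cX\to\cX$ be the projection. As $F$ has positive degree, $F(x,1)=0$. So on the fibers of $L$ only the trivial exponential of $\Z/p$ is in the support. By Lemma \ref{finite} the complex $M=Rq_*\cEnd L$ is perfect and commutes with base change. By Lemma \ref{image}(1) its support contains every marked point of characteristic $p$.

Multiplication by $\eta^d$ on $\cEnd L$ induces a self map $w$ of $M$ with $pw=0$. We check that it is an $F$-map. Let $v=(x,g)$ with $g$ in a vectorial group $D$. On $BD$ we have $F^{p^n}=\Phi_p(z)$ for some $n$ and $z$, by Lemma \ref{vectorial}(1). The class $\eta^{dp^n}-z$ vanishes on $\supp L_D$, so it is nilpotent on $\cEnd L_D$. Hence $w^{p^n}-z\otimes\id$ is a nilpotent self map of $M_D$. Lemma \ref{tensor}(1) now gives $\sigma_v(w)\subset\{F(v)\}$.

Next let $S$ be the bundle associated with $S_r$ and the faithful bundle. Its rank is a power of $p$, so its support contains every marked point of characteristic other than $p$. In characteristic $p$ its support is given by $C_{<r}=0$. For large $r$ the function $F$ vanishes there. So zero is an $F$-map on $S$.

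The support of $M\oplus S$ is everything. By Corollary \ref{detect} we have $\cO\in\langle M\oplus S\rangle$. Apply Lemma \ref{thick}.
\end{proof}

\section{Modifications}
A stack need not have enough vector bundles for Propositions \ref{realize} and \ref{graph}. We will create them by blowing up, and then descend the resulting class.

Let $\cX$ be reduced and nonempty. By a \emph{modification} we mean a proper schematic morphism $b:\cX'\to\cX$, with $\cX'$ reduced, which is an isomorphism over a nonempty open substack with dense inverse image. It need not be surjective. A composite of modifications is a modification. The inverse image of a faithful bundle is faithful, as $b$ is separated.

Let $\cF$ be coherent on $\cX$. It is locally free of some rank $n$ on a nonempty open $\cU$. The reduced closure of $\cU$ in the Grassmannian of rank $n$ quotients of $\cF$ is a modification. The tautological bundle $\cF'$ is a quotient of the underived inverse image of $\cF$, with kernel vanishing on $\cU$. So any map from $\cF$ to a vector bundle, on $\cX$ or on a chart, induces a map on $\cF'$. We call this \emph{flattening $\cF$}.

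The next lemma is a weak form of Chow's lemma for stacks. We recall the idea from work of Rydh.

\begin{Lemma}\label{Chow}
Some modification of $\cX$ has a faithful vector bundle.
\end{Lemma}
\begin{proof}
Let $\pi:X\to\cX$ be a chart. It is an affine morphism, and $\pi_*\cO_X$ is the union of its coherent subsheaves \cite[Proposition 15.4]{LMB}. The sections of $\pi^*\pi_*\cO_X$ are the functions on $X\times_\cX X$. Choose a coherent subsheaf $\cF\supset\cO$ so that $\pi^*\cF$ contains generators $f_i$ of this algebra over $\cO(X)$. Restriction to the diagonal gives $\epsilon:\pi^*\cF\to\cO_X$. On the inertia group over $X$ one has $f_i(h)=\epsilon(hf_i)$.

Now flatten $\cF$. Over $X\times_\cX\cX'$ the $f_i$ give sections of $\cF'$, and $\epsilon$ gives a linear form on it. The inertia group of $\cX'$ is closed in the inverse image of that of $\cX$. So its coordinate algebra is generated by matrix coefficients of $\cF'$.
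\end{proof}

\begin{Lemma}\label{upstairs}
Let $F\in R_p(\cX)$ be homogeneous of degree $pd$, with $d$ a positive integer. On some modification of $\cX$ the structure sheaf admits an $F$-map.
\end{Lemma}
\begin{proof}
We may assume $\cX$ has a faithful bundle. Adding the regular representation of $\Z/p$ gives a faithful bundle $\cE$ on $\tilde\cX$. Form $\cP$ with $\delta=pd$. It maps to the direct image of the structure sheaf of $V_p(\tilde\cX)$. For large $r$ the image subsheaf contains the section $F-\Phi_p(\eta^d)$. Let $\cJ\subset\cP$ be the inverse image of the subsheaf generated by this section. It is coherent, and its zero set among the marked points of characteristic $p$ is the graph of $F$.

View $\cJ$ as a coherent sheaf on $\cX$ with an action of $\Z/p$, and flatten it. The action passes to $\cJ'$, and $\cJ'$ maps to the inverse image of $\cP$. Its zero set is the graph of $F$ over $\cX'$. Apply Propositions \ref{realize} and \ref{graph}.
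\end{proof}

In the two descent lemmas $\cX$ is any stack, and classes are homogeneous of even degree.

\begin{Lemma}\label{thicken}
Let $\cX_0\subset\cX$ be defined by a nilpotent ideal $I$. Every $p$-primary class $z_0$ on $\cX_0$ has a $p^n$-th power that lifts to a $p$-primary class on $\cX$.
\end{Lemma}
\begin{proof}
We may assume $I^2=0$. The connecting map $\partial:H^*(\cX_0)\to H^{*+1}(\cX,I)$ is a derivation. So $\partial(z_0^{p^n})=p^nz_0^{p^n-1}\partial z_0$, which vanishes for large $n$. Let $z$ be a lift of $z_0^{p^n}$. Some $p^cz$ comes from $H^*(\cX,I)$ and thus has square zero. So $z^p$ is $p$-primary.
\end{proof}

\begin{Lemma}\label{glue}
Let $b:\cX'\to\cX$ be proper and schematic, and an isomorphism outside a closed substack $\cZ$. Let $z'$ and $z_0$ be $p$-primary classes of the same degree on $\cX'$ and $\cZ$. Suppose their difference on $b^{-1}\cZ$ is nilpotent. Then for some $n$ there is a $p$-primary class on $\cX$ that pulls back to $z'^{p^n}$ and to $z_0^{p^n}$.
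\end{Lemma}
\begin{proof}
Let $I$ be the ideal of $\cZ$. Let $\cZ_m$ be defined by $I^m$, and put $\cZ'_m=b^{-1}\cZ_m$. Let $P_m$ be the homotopy fiber product of $Rb_*\cO_{\cX'}$ and $\cO_{\cZ_m}$ over $Rb_*\cO_{\cZ'_m}$. There is an inverse system of triangles $\cO\to P_m\to T_m$, where $T_m$ is the cone of $I^m\to Rb_*(I^m\cO_{\cX'})$.

Each $\bigoplus_m\mathcal H^i(T_m)$ is finitely generated over the Rees algebra $\bigoplus_mI^m$, by \cite[3.3.2]{EGA} on a chart. It vanishes outside $\cZ$, so it is killed by some $I^c$. For large $m$ the image of $\mathcal H^i(T_{m+c})$ in $\mathcal H^i(T_m)$ is therefore $I^c\mathcal H^i(T_m)=0$. The $T_m$ have cohomology in a fixed finite range of degrees. So a long enough composite of such transition maps is zero in the derived category. Fix $m$ so that $T_m\to T_1$ is zero.

We may replace $z'$ and $z_0$ with their $p^n$-th powers. By Lemma \ref{thicken} we may then lift $z_0$ to a $p$-primary class on $\cZ_m$. Its difference with $z'$ on $\cZ'_m$ is nilpotent by Lemma \ref{openclosed}. By Lemma \ref{binomial} we may assume it is zero. So the pair comes from $H^*(\cX,P_m)$. Its image in $H^*(\cX,P_1)$ lifts to a class $z$ on $\cX$, which has the required inverse images. Some $p^cz$ vanishes on $\cZ$ and on its complement, so it is nilpotent by Lemma \ref{openclosed}. Hence a $p^n$-th power of $z$ is $p$-primary.
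\end{proof}

\section{Proof of the main result}
\subsection*{Proof of Theorem \ref{stacks}}
Part (1) is Corollary \ref{detect}(2) with $L=\cO$, because $V_p(\cX)$ is reduced.

For part (2) we use noetherian induction on $\cX$. Replacing $F$ with a $p^n$-th power, we may assume its degree is $pd$ for a positive integer $d$. As $V_p(\cX)=V_p(\cX_{\mathrm{red}})$, Lemma \ref{thicken} allows us to assume that $\cX$ is reduced. By Lemma \ref{upstairs} there is a modification $b:\cX'\to\cX$ and a $p$-primary class $z'$ on $\cX'$ with $\Phi_p(z')=F^{p^n}$.

Choose a closed substack $\cZ\neq\cX$ outside which $b$ is an isomorphism. By induction, after increasing $n$, there is a $p$-primary class $z_0$ on $\cZ$ with $\Phi_p(z_0)=F^{p^n}$. On $b^{-1}\cZ$ the difference $z'-z_0$ is killed by $\Phi_p$. Being $p$-primary, it is killed by the other $\Phi_\ell$ too. So it is nilpotent by part (1). Let $z$ be the class given by Lemma \ref{glue}. Every marked point of $\cX$ comes from $\cX'$ or from $\cZ$. Therefore $\Phi_p(z)=F^{p^{n'}}$ for some $n'$.\qed

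\subsection*{Proof of Theorem \ref{main}}
Put $X=\Spec A$ and $\cX=[X/G]$. Then $V_p$ is the reduced scheme underlying the affine scheme $X\times_\cX V_p(\cX)$. So $R_p(\cX)$ embeds in $R_p^G$, and this defines the map $\Phi_p$ of the introduction. Conversely, lift a homogeneous $F\in R_p^G$ to a homogeneous function on $X\times_\cX V_p(\cX)$. Its two inverse images, under the action and under the projection, agree at all geometric points. So they differ by a nilpotent, and a $p^n$-th power of the lift descends to $V_p(\cX)$. Now apply Theorem \ref{stacks}.\qed

\section{Consequences for earlier work}\label{consequences}
First let $A=\kk=K$ have characteristic $p$. If $G$ is a finite group, then by Lemma \ref{invectorial} and Example \ref{small} the set $V_p(K)$ is the union of the spaces $E\otimes_{\F_p}K$, with $E$ running over the elementary abelian $p$-subgroups. This is the picture of \cite{Quillen}. If $G$ is the $r$-th Frobenius kernel of $\GL_N$, then $g_C$ lies in $G$ exactly when $C_j=0$ for $j\geq r$. We find the variety of commuting $r$-tuples of \cite{SFB1}, \cite{SFB2}. For any other finite group scheme, Theorem \ref{main} presents the spectrum studied in \cite{FP07} as the quotient of a scheme given by matrix equations.

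We now turn to reductive groups. Let $G$ be reductive over $\kk$, let $A$ be finitely generated and let $M$ be a noetherian $AG$-module. We use two results. By power reductivity, if $B\to B'$ is an equivariant surjection of commutative algebras, then every invariant of $B'$ has a power that lifts to an invariant of $B$ \cite[Proposition 6, Theorem 12]{FvdK}, \cite[Remark 10.3]{vdK}. And \cite[Theorem 10.5]{vdK} includes the following statements.
\begin{itemize}
\item Each $H^i(G,M)$ is finitely generated over $A^G$.
\item $H^*(G,A)$ is finitely generated over $\kk$ if it has bounded torsion, or if $H^\even(G,A/pA)$ is a noetherian $H^\even(G,A)$-module for all $p$.
\item When $H^*(G,A)$ is finitely generated, $H^*(G,M)$ is a noetherian module over it.
\end{itemize}

\subsection*{Proof of Corollary \ref{criterion}}
As $G$ is smooth, it acts on the reduced ring $R_p$, and $R_p^G$ is the usual ring of invariants.

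Assume (a). By Theorem \ref{main}(2) the ring $R_p^G$ vanishes in positive degrees. Let $v=(x,C)$ be a $K$-point of $V_p$. Suppose the closure of its orbit in $V_p\otimes_\kk K$ misses the closed subscheme $C=0$. Let $B'$ be the coordinate ring of their disjoint union. Write $K$ as a quotient of a polynomial ring $\kk[T]$ in possibly infinitely many variables. Then $B'$ is a quotient of $R_p[T]$, so its idempotent with value one on the orbit and zero on $C=0$ lifts to $R_p^G[T]$. The lift has degree zero, but it separates $(x,C)$ from $(x,0)$. This is absurd.

So the orbit closure meets $C=0$. Choose $m$ so that $C_0,\dots,C_m$ span all the $C_j$. The orbit closure of $(x,C_0,\dots,C_m)$ in $\Spec(A\otimes_\kk K)\times\gl_N^{m+1}$ meets the closed stable subset where the matrices vanish. By the Hilbert--Mumford criterion \cite[Theorem 1.4]{Kempf} this subset is reached along a cocharacter. This is (c).

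Assume (c). An invariant of positive degree on $V_p$ is constant along the cocharacter and vanishes in the limit. So it is zero. By Theorem \ref{main}(1) all classes of positive degree in $H^*(G,A)$, and in each $H^*(G,A/pA)$, are nilpotent. The algebra $H^*(G,A/pA)$ has bounded torsion, so it is finitely generated. It therefore vanishes in high degrees, and is a noetherian $A^G$-module. It follows that $H^*(G,A)$ is finitely generated, so it vanishes in high degrees as well. Then so does its noetherian module $H^*(G,M)$. This is (b), which contains (a).\qed

\medskip
Suppose $G$ is split, with maximal unipotent subgroup $U$. In the terminology of \cite{vdK}, a module $M$ has finite Grosshans filtration dimension if $H^i(G,M\otimes_\kk\kk[G/U])=0$ for $i\gg0$. There a good Grosshans filtration on $A$ is shown to be sufficient for this. Corollary \ref{criterion}, applied to the finitely generated algebra $A\otimes_\kk\kk[G/U]$, gives a condition that is necessary and sufficient.

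\begin{Corollary}
Every noetherian $AG$-module has finite Grosshans filtration dimension if and only if $A\otimes_\kk\kk[G/U]$ satisfies condition \textup{(c)} of Corollary \ref{criterion}.\qed
\end{Corollary}

\begin{Example}
Let $\kk$ be $\F_p$ or $\Z_{(p)}$, and let $A$ be the coordinate ring of the space of binary forms of degree $n$. Then $H^i(\SL_2,A)$ is nonzero for infinitely many $i$ exactly when $p\leq n$. Indeed, after conjugation a nontrivial exponential lies in $U=\Ga$. View forms as polynomials $f(s)$ of degree at most $n$, on which $U$ acts by translation. Along a cocharacter that contracts the exponential, $f$ has a limit exactly when $\deg f\leq n/2$. A polynomial fixed by a nontrivial subgroup scheme of $U$ has degree divisible by $p$. So (c) holds if $p>n$. If $p\leq n$, then it fails for $f=s^{p\lfloor n/p\rfloor}$, which is fixed by $\Gar1$.
\end{Example}

We end with a case in which the base is $\Z$ and the group is far from reductive. Let $G$ be the group scheme of power series $s+b_1s^2+\cdots$ under composition, acting on the Lazard ring $A$. Then $H^*(G,A)=\Ext^*_{MU_*MU}(MU_*,MU_*)$ is the $E_2$-term of the Adams--Novikov spectral sequence of the sphere \cite{Ravenel}. A point of $V_p$ is now a formal group law in characteristic $p$, together with an exponential in its group of strict automorphisms. We obtain an integral counterpart of the theorem of \cite{Palmieri}.

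\begin{Corollary}
Both parts of Theorem \ref{main} hold for $\Ext^*_{MU_*MU}(MU_*,MU_*)$.
\end{Corollary}
\begin{proof}
The group of series modulo $s^{n+2}$ acts on the subring of $A$ generated by the coefficients of the terms of degree at most $n+1$. Theorem \ref{main} applies to these pairs. Both $H^*(G,A)$ and $R_p$ are the colimits of the corresponding rings. Invariance of a function means that one element of $R_p\otimes\Z[G]$ is nilpotent, so it holds at a finite stage. This gives (2).

For (1), let $z$ be killed by all $\Phi_p$, and represent it at a finite stage. By Theorem \ref{main} over $\Q$, a power of the representative is killed by a positive integer. So only finitely many $\Phi_p$ are nonzero on it. They all vanish at a later stage, where $z$ is then nilpotent.
\end{proof}

\end{document}
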